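\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsfonts,amsmath,amssymb}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\newcommand{\topic}[1]{\medskip\noindent{\bf\em #1}}

\begin{document}

\title{Rotating black holes as bombs\\ for vector fields of every mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Black hole bombs for vector fields}
\institute{}
\maketitle

\begin{abstract}
Black hole spin measurements constrain massive vector (Proca) fields because these fields make the Kerr solution unstable. The evidence for the instability is of two kinds: 1) formal expansions for slow rotation or light fields, and 2) numerical calculations. Here I give a proof. Every rotating Kerr black hole, including the extremal one, is linearly unstable to a Proca field of any mass $\mu>0$. Whenever $\mu<m\Omega_H$, where $m$ is the azimuthal number and $\Omega_H$ the angular velocity of the horizon, each of the three polarizations has infinitely many growing modes. For light fields I prove the leading-order growth rates of all multipoles and overtones at any subextremal spin, including a formula that had been conjectured for axial modes. I also find an explicit mass above which no mode with a given $m$ can grow. For small dimensionless spin $\chi$ this locates the end of the instability up to a relative error $O(\chi^2)$.
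\end{abstract}

\section{Introduction}

A rotating black hole (BH) amplifies bosonic waves of frequency $0<\omega<m\Omega_H$. If the waves are confined the amplification repeats, and the result is a ``BH bomb'' \cite{PT}. The mass of the field is enough to provide the confinement \cite{DDR,ZE,Det}. For this reason, observations of spinning BHs can be used to look for ultralight particles \cite{AD,BCP}.

Vector fields are especially interesting, because they grow faster than scalars. Berti's review \cite{Berti}, which is my starting point, describes how the instability constrains their mass. Its argument relies on the work of Pani et al.\ \cite{Pani1,Pani2}, who expanded the Proca equation to second order in the BH spin and fitted numerical growth rates. Much has been learned since. The rates were computed numerically for rapid rotation \cite{East,Cardoso}. Frolov, Krtou\v{s}, Kubiz\v{n}\'ak and Santos (FKKS) separated the equation \cite{FKKS}, building on an ansatz of Lunin \cite{Lunin}, and Dolan found examples of all three polarizations among the separated solutions \cite{Dolan}. For small coupling\footnote{I set $G=c=\hbar=1$. The BH has mass $M$ and angular momentum $aM$, and $\chi=a/M$.} $\alpha=M\mu$ the rates were obtained by formal asymptotic matching \cite{BLT,Baumann} and from a worldline effective theory \cite{CLP}. Connection formulas for the radial equation have also appeared \cite{SW}.

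Rigorous results are much scarcer. Shlapentokh-Rothman proved that {\em scalar} fields on subextremal Kerr are unstable for certain open intervals of masses, of unspecified length, that accumulate at $m\Omega_H$ \cite{SR}. FKKS asked for a proof in the vector case \cite{FKKS}, and I am not aware of one for any spin or mass. Baumann et al.\ derived the general small-$\alpha$ rates of polar (``electric'') modes, but for axial (``magnetic'') modes they conjectured a formula and tested it numerically \cite{Baumann}. Analytical upper bounds on the unstable masses are known for scalars \cite{Beyer,Hod}, and their extension to vectors was proposed as an open problem in \cite{RRB}.

This paper addresses these three questions. I will show that: 1) the Proca instability exists for every nonzero spin, every mass and all three polarizations (Theorem~\ref{th:all}); 2) the small-$\alpha$ rates of \cite{Baumann}, including the conjectured ones, are the true asymptotics (Theorem~\ref{th:rate}); and 3) at fixed $m$ the instability ends below an explicit mass (Theorem~\ref{th:stable}). The proof of the first result also applies to scalars, where it extends \cite{SR} to all masses and settles a conjecture made in that paper.

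\section{Finding all three polarizations}
\label{sec:sep}

I use Boyer-Lindquist coordinates with $0<a\le M$, $x=\cos\theta$, $\Sigma=r^2+a^2x^2$, $\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-)$ and $\Omega_H=a/(2Mr_+)$. The field equation is
\be\label{proca}
\nabla_bF^{ab}+\mu^2A^a=0\,,\qquad F_{ab}=\nabla_aA_b-\nabla_bA_a\,.
\ee
A {\em mode} is a nonzero solution proportional to $e^{-i\omega t+im\phi}$ that is smooth in the exterior up to and including the future horizon, and that has finite energy outside a large sphere at fixed $t$. It is {\em growing} if $\im\omega>0$. Complex conjugation reverses the sign of $m$, and I take $m\geq1$ throughout.

Let me state the separation result in the form I need. Given a constant $\lambda\ne0$, set
\begin{gather*}
c=a\omega\,,\quad k=m-c\,,\quad z=\omega\lambda\,,\quad b=a/\lambda\,,\quad s=z+bk\,,\\
K=\omega r^2-ak\,,\quad K_x=k+cx^2\,,\quad \rho=r^2+\lambda^2\,,\quad q=1-b^2x^2\,,
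\end{gather*}
so that $zb=c$. Suppose that $R(r)$ and $S(x)$ satisfy
\begin{gather}
(pR')'+VR=0\,,\qquad p=\frac{\Delta}{\rho}\,,\qquad
V=\frac{K^2}{\Delta\rho}+\frac{s(\lambda^2-r^2)}{\rho^2}-\mu^2\,,\label{rad}\\
\left[\frac{1-x^2}{q}S'\right]'-\left[\frac{K_x^2}{(1-x^2)q}+\frac{s(2-q)}{q^2}-\mu^2\lambda^2\right]S=0\,.\label{ang}
\end{gather}
Let $Z=RSe^{-i\omega t+im\phi}$, and introduce the vectors
\[
l_\pm=\partial_r\pm\frac{(r^2+a^2)\partial_t+a\partial_\phi}{\Delta}\,,\qquad
e_\pm=\partial_x\pm\frac{i\,\xi}{1-x^2}\,,
\]
where $\xi=\partial_\phi+a(1-x^2)\partial_t$. Then the vector field
\be\label{ansatz}
A=\frac{\Delta}{2\Sigma}\sum_\pm\frac{(l_\mp Z)\,l_\pm}{1\mp ir/\lambda}
+\frac{1-x^2}{2\Sigma}\sum_\pm\frac{(e_\mp Z)\,e_\pm}{1\pm bx}
\ee
solves Eq.~(\ref{proca}) \cite{FKKS}. These are Eqs.~(8)--(13) of \cite{Dolan}, whose separation constant is $1/\lambda$.

\topic{Removing the apparent singularities.}
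Define
\[
U=\frac{\Delta R'+srR}{\rho}\,,\qquad T=\frac{(1-x^2)S'-sxS}{q}\,,\qquad
\varepsilon=\frac{\mu^2-\omega^2}{\omega^2}\,.
\]
Because of the factorizations
\be\label{fact}
K^2+s^2r^2=\rho\,(\omega^2r^2+b^2k^2)\,,\qquad K_x\pm sx=(k\pm zx)(1\pm bx)\,,
\ee
Eqs.~(\ref{rad}) and (\ref{ang}) are equivalent to the systems
\be\label{radsys}
\Delta R'=-srR+\rho U\,,\qquad \Delta U'=(\mu^2\Delta-\omega^2r^2-b^2k^2)R+srU
\ee
and
\be\label{angsys}
\begin{split}
(1-x^2)S'&=sxS+qT\,,\\
(1-x^2)T'&=[k^2-z^2-\varepsilon z^2(1-x^2)]S-sxT\,.
\end{split}
\ee
Their only finite singular points are $r=r_\pm$ and $x=\pm1$. The identity
\be\label{msq}
s^2+(1-b^2)(k^2-z^2)=m^2
\ee
shows that the exponents at $x=\pm1$ are $m/2$ and $-m/2$. I call $\lambda$ an {\em angular eigenvalue} if (\ref{angsys}) has a nonzero solution with exponent $m/2$ at both poles. In this case $Se^{im\phi}$ is smooth on the sphere.

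\topic{The angular eigenvalues.}
A few closed-form solutions are known at the threshold $\omega=\mu$ \cite{Dolan,HW}. In fact the threshold problem can be solved for every multipole. I label the solutions by integers $j\ge m$ and $\ell\in\{j-1,j,j+1\}$, which play the role of total and orbital angular momentum, and I write $L=\ell(\ell+1)$. Modes with $j=\ell$ are axial, and the others are polar.

\begin{lemma}\label{lem:ang}
(i) Let $0<a\mu<m/2$. For each $(\ell,j)$ there is an angular eigenvalue $\lambda\neq0$ with $b^2\ne1$, analytic in $(\omega,\mu)$ near $\omega=\mu$ and real for real $\omega$. At $\omega=\mu$ it solves
\be\label{cubic}
\Phi(z)\equiv z^3+z^2-(L-m^2+k^2)z+ck=0\,.
\ee
The root satisfies $z\le-k$, $0<z<c$ or $z>k$ for $j=\ell+1$, $\ell$ or $\ell-1$, respectively.

(ii) Near $(c,\varepsilon)=(0,0)$ there are eigenvalues, analytic in $(c,\varepsilon)$ and real for real arguments, such that up to errors $O(|c|+|\varepsilon|)$
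\be\label{zlim}
z=-(\ell+1)\ \ (j=\ell+1),\qquad b=L/m\ \ (j=\ell),\qquad z=\ell\ \ (j=\ell-1).
\ee
\end{lemma}

\begin{proof}
Consider the Frobenius solution
\[
(S,T)\sim(1-x^2)^{m/2}\,(s-m,\;k^2-z^2)\qquad (x\to1)\,,
\]
which is analytic in the parameters. The system is invariant under $(x,S,T)\to(-x,S,-T)$. We therefore have an eigenvalue whenever this solution is nonzero and $S(0)T(0)=0$.

For $\varepsilon=0$, substitution and Eq.~(\ref{msq}) show that the solution is
\[
S=(1-x^2)Y'+sxY\,,\qquad T=(k^2-z^2)Y\,,
\]
where $Y\sim(1-x^2)^{m/2}$ solves Legendre's equation
\[
[(1-x^2)Y']'+\left[{\cal L}-\frac{m^2}{1-x^2}\right]Y=0\,,\qquad {\cal L}=s+z^2+m^2-k^2\,.
\]
Hence $S(0)T(0)=(k^2-z^2)Y(0)Y'(0)$. Write ${\cal L}=l(l+1)$. The Wronskian of $Y(x)$ and $Y(-x)$ shows that $Y(0)Y'(0)$ is a nonzero constant times $1/[\Gamma(m-l)\Gamma(m+l+1)]$ \cite[\S14.2]{DLMF}. Its zeros in ${\cal L}$ are simple, and they lie at ${\cal L}=\ell(\ell+1)$ with integer $\ell\ge m$.

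Now $z({\cal L}-L)=\Phi(z)$, and
\[
\Phi(0)=ck\,,\qquad \Phi(c)=c\,(m+2mc-L)\,,\qquad \Phi(\pm k)=k\,[m\pm(m^2-L)]\,.
\]
Take $0<c<m/2$, so that $c<k$. For $\ell\ge m$ these values give three distinct roots: one below $-k$, one in $(0,c)$ and one in $[k,\infty)$. The last equals $k$ only if $\ell=m$, in which case it is not on our list. The listed roots are thus simple and have $z^2\ne k^2$, so they are simple zeros of $S(0)T(0)$. For $\ell=m-1$ take $z=-k$. Then $s-m=-2m\neq0$ and $Y(0)Y'(0)\ne0$, and the factor $k^2-z^2$ supplies a simple zero. The implicit function theorem gives (i). Note that $b>1$ for $j=\ell$, and $|b|<1$ otherwise.

For (ii) apply the same argument at $c=\varepsilon=0$. For polar modes the unknown is $z$, with $b=c/z$, and at this point ${\cal L}=z^2+z$. For axial modes the unknown is $b$, with $z=c/b$, and ${\cal L}=bm$. The zeros (\ref{zlim}) are again simple. \qed
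\end{proof}

\topic{Regularity of the field.}
Suppose that $\lambda$ is one of these eigenvalues, that $Z$ is smooth at the future horizon, and that $R$ decays exponentially. Then (\ref{ansatz}) is a mode, for the following reasons.

The first sum is smooth because $l_-$ and $\Delta l_+$ are smooth at the future horizon and $\lambda$ is nearly real. In the second sum the denominators $1\pm bx$ cancel (cf.\ \cite{Dolan}), since by Eq.~(\ref{fact})
\[
(1-x^2)S'\mp K_xS=(1\mp bx)\,[(1\pm bx)T\mp(k\mp zx)S]\,.
\]
On the axis $q\ne0$, and the second term of (\ref{ansatz}) is $(\Sigma q)^{-1}$ times a contraction of $dZ$ with the tensors $(1-x^2)\partial_x\otimes\partial_x+\xi\otimes\xi/(1-x^2)$ and $x\,\partial_x\wedge\xi$. Both are smooth there. Finally $A\ne0$, because $l_\pm$ and $e_\pm$ form a basis and $dZ\ne0$.

\section{Quasibound states and superradiance}
\label{sec:dyn}

We are left with the radial equation. The idea of encoding the inner region in a correction to the principal quantum number comes from quantum defect theory \cite{Seaton}. Continuation to complex $r$ is familiar from monodromy methods for BH scattering \cite{MN,Castro}. For massive fields near threshold on spherical BHs see \cite{PSV,Gunara}.

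\subsection{An exact quantization condition}
\label{sec:quant}

Set $\kappa=\sqrt{\mu^2-\omega^2}$ with $\re\kappa>0$, and define the effective principal number $\nu=M(2\omega^2-\mu^2)/\kappa$. In terms of $\nu$,
\be\label{omnu}
\hat\kappa\equiv\frac{\kappa}{M\mu^2}=\frac{2}{\nu+\sqrt{\nu^2+8\alpha^2}}\,,\qquad
\frac\omega\mu=1-\frac{\alpha^2}{2\nu^2}+O\!\left(\frac{\alpha^4}{\nu^4}\right),
\ee
where the last expression is a convergent real power series in $\alpha^2/\nu^2$. I fix $(\ell,j,m)$ and consider two limits, with $n$ an integer:
\begin{itemize}
\item[(A)] $n\to\infty$, with $\nu-n$ in a fixed disc and $M,a,\mu$ fixed. Here $0<\mu\le m\Omega_H$, with strict inequality if $a=M$.
\item[(B)] $\mu\to0$ and $a\to a_0\in[0,M)$, with $M$ and $n\ge\ell+1$ fixed and $|\nu-n|\le1/4$.
\end{itemize}
Since $a\Omega_H=r_-/(2M)$, Lemma~\ref{lem:ang}(i) applies in limit (A). Part (ii) applies in limit (B). All limits below are uniform in $\nu$.

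I will use the standard theorem on irregular singular points of rank one \cite[Ch.~7, \S2]{Olver}. If the two formal solutions at $\zeta=\infty$ have exponential factors $e^{\pm\zeta}$, then the solution that decays like $e^{-\zeta}$ keeps its asymptotic expansion throughout $|\arg\zeta|<3\pi/2$, and the expansion can be differentiated.

For two solutions of (\ref{rad}), the Wronskian $W[f,g]=p(fg'-f'g)$ is constant. For real $\omega$ the flux ${\cal F}[f]=p\im(\bar ff')$ is constant on each real interval that avoids $r_\pm$, and direct expansion gives
\be\label{pluecker}
|W[f,\bar g]|^2-|W[f,g]|^2=4{\cal F}[f]\,{\cal F}[g]\,.
\ee

\topic{The horizon solution.}
The function $Z$ is smooth at the future horizon when $Re^{i\int K\,dr/\Delta}$ is smooth at $r_+$. For $a<M$ this selects the Frobenius solution
\be\label{RH}
R_H=(r_+-i\lambda)\left(\frac{r-r_+}{r-r_-}\right)^{iP}[1+O(r-r_+)]\,,\qquad P=-\frac{K(r_+)}{r_+-r_-}\,.
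\ee
For $a=M$ the horizon is an irregular singular point of rank one, and $K(M)<0$ at $\omega=\mu$. In this case I take the solution $R_H\sim(M-i\lambda)e^{-i\int K\,dr/\Delta}$ that decays as $r\to M+i0$. Its expansion holds for $0\le\arg(r-M)\le\pi$, so $Z$ is smooth up to the horizon. In both cases $R_H$ is analytic in $\omega$, and for real $\omega$ and $r>r_+$
\be\label{FH}
{\cal F}[R_H]=-K(r_+)=2Mr_+(m\Omega_H-\omega)\,.
\ee

\topic{The solutions at infinity.}
For large $|r|$ set $\Psi=\sqrt p\,R$ and $X=M\mu^2r$. Then $d^2\Psi/dr^2=Q\Psi$, where
\[
Q=\frac{\mu^2\rho}{\Delta}-\frac{K^2}{\Delta^2}+\frac{s(r^2-\lambda^2)}{\rho\Delta}+\frac{(\sqrt p)''}{\sqrt p}\,.
\]
Expanding in $1/r$ gives
\be\label{coul}
\frac{d^2\Psi}{dX^2}=\left[\hat\kappa^2-\frac{2\nu\hat\kappa}{X}+w(X)\right]\Psi\,,
\ee
with $w$ rational. In limit (A), $X^2w$ is uniformly bounded outside some fixed disc and converges to its value at $\omega=\mu$. In limit (B) we have $\lambda=O(1/\mu)$ and $s+\mu^2\lambda^2=L+O(\alpha)$, so $X^2w\to L$ uniformly outside {\em any} disc centered at $X=0$.

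On the positive axis there is a turning point, but on the negative axis the Coulomb term is repulsive. I therefore start from $\tau=-X>0$. Far enough along either limit, both terms of $Q_0=\hat\kappa^2+2\nu\hat\kappa/\tau$ have argument in $[-\pi/4,\pi/4]$. It follows that $\re\sqrt{Q_0}>0$, that $|Q_0|\geq{\rm const}/\tau$, and that
\[
\left|Q_0^{-1/4}\,\partial_\tau^2Q_0^{-1/4}\right|+\left|w\,Q_0^{-1/2}\right|=O(\tau^{-3/2})
\]
uniformly. The Liouville-Green theorem \cite[Ch.~6, Thm.~11.1]{Olver} bounds the relative error of the WKB solution in terms of the integral of this quantity from $\tau$ to infinity. We obtain a solution
\be\label{LG}
\Psi_*=Q_0^{-1/4}\exp\Big(-\int_1^\tau\sqrt{Q_0}\,d\tau'\Big)\,[1+O(\tau^{-1/2})]\,.
\ee
The Volterra series that defines it converges uniformly. Hence $\Psi_*$ is analytic in $\nu$, continuous in $\mu$ and real for real $\nu$. By dominated convergence it tends, with its derivative, to the decaying solution of the limiting equation.

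Let $\Psi_\pm=\sqrt p\,R_\pm$ be the continuations of $\Psi_*$ to the positive axis along large semicircles in the upper ($+$) and lower ($-$) half-planes. They also converge at fixed $X$, by continuous dependence of solutions on parameters. For real $\omega$ we have $R_-=\bar R_+$.

At fixed $\nu$, the behavior $\Psi_*\sim{\rm const}\times e^{\kappa r}(-r)^{-\nu}$ holds for $|\arg(-\kappa r)|<3\pi/2$. On the positive axis, therefore, $\Psi_\pm\sim{\rm const}\times e^{\pm i\pi\nu}e^{\kappa r}r^{-\nu}$ with the same constant. The growing part cancels in $e^{-i\pi\nu}R_+-e^{i\pi\nu}R_-$. If $R_+$ and $R_-$ are independent, this combination is the exponentially decaying solution. We then have a mode exactly when
\be\label{quant}
e^{2\pi i\nu}={\cal S}(\nu)\equiv\frac{W_+}{W_-}\,,\qquad W_\pm=W[R_H,R_\pm]\,.
\ee
For real $\omega$, Eqs.~(\ref{pluecker}) and (\ref{FH}) give
\be\label{unit}
|W_-|^2-|W_+|^2=8Mr_+(m\Omega_H-\omega)\,{\cal F}[R_+]\,.
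\ee

The next lemma controls the {\em relative} error in the growth rate, however small the rate may be.

\begin{lemma}\label{lem:root}
In either limit, suppose that $R_\pm$ are independent and that ${\cal S}\to e^{2\pi i\delta}$ uniformly for $|\nu-n-\delta|\le1/4$. Then there is a mode with $\nu=n+\delta+o(1)$, and
\be\label{imom}
\im\omega=\frac{\mu\alpha^2}{n^3}\,\im\nu\,[1+o(1)]\,.
\ee
If $\delta$ is real, then moreover
\be\label{imnu}
\im\nu=-\frac{1}{4\pi}\ln|{\cal S}(\re\nu)|^2\,[1+o(1)]\,.
\ee
\end{lemma}

\begin{proof}
Write ${\cal S}=e^{2\pi i\vartheta}$, with $\vartheta$ analytic and $\vartheta\to\delta$. Rouch\'e's theorem gives a root of $\nu-\vartheta(\nu)=n$, and $\nu-n\to\delta$. Integrating $d\omega/d\nu$ from $\re\nu$ to $\nu$ gives (\ref{imom}). By Cauchy's estimate $\vartheta'\to0$ on a smaller disc. If $\delta$ is real this disc contains $\re\nu$, so
\[
\im\nu=\im\vartheta(\nu)=\im\vartheta(\re\nu)+o(1)\im\nu\,.
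\]
This is (\ref{imnu}). \qed
\end{proof}

\subsection{Unstable dynamics at any mass: highly excited states}
\label{sec:all}

\begin{theorem}\label{th:all}
Let $0<a\le M$, $m\ge1$ and $0<\mu<m\Omega_H$. For each $j\ge m$, each $\ell\in\{j-1,j,j+1\}$ and every sufficiently large integer $n$, the Proca equation has a growing mode. As $n\to\infty$,
\be\label{ryd}
\re\omega=\mu\left[1-\frac{\alpha^2}{2n^2}+O(n^{-3})\right],\qquad
\im\omega=\frac{\mu\alpha^2\ln{\cal A}}{4\pi n^3}\,[1+o(1)]\,.
\ee
Here ${\cal A}$ is the ratio of reflected to incident flux for the same $(\ell,j,m)$ at $\omega=\mu$, and $1<{\cal A}<\infty$.

If $a<M$, each $(\ell,j)$ also has infinitely many growing modes at $\mu=m\Omega_H$. Any finite number of them persist for all $\mu$ slightly above $m\Omega_H$.
\end{theorem}

Since we can always choose $m>\mu/\Omega_H$, {\em every rotating Kerr BH is unstable for every $\mu>0$}. Equation~(\ref{ryd}) involves no expansion in $\alpha$ or $\chi$. It says that the energy grows by a factor ${\cal A}$ in each Keplerian period $2\pi n^3/(\mu\alpha^2)$, as the picture of Press and Teukolsky suggests.

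\topic{Scattering at threshold.}
In limit (A), $W_\pm$ converge to their values at $\omega=\mu$. There Eq.~(\ref{LG}) becomes $\Psi_*\sim{\rm const}\times\tau^{1/4}e^{-\sqrt{8\tau}}$. The limiting equation has rank one in the variable $\sqrt\tau$, so this behavior holds for $|\arg\tau|<3\pi$. Therefore
\[
\Psi_\pm\sim{\rm const}\times e^{\mp i\pi/4}X^{1/4}e^{\pm i\sqrt{8X}}\,.
\]
Thus $R_+$ is outgoing, $R_-$ is ingoing, the two are independent, and ${\cal F}[R_+]>0$. In particular $W_+$ and $W_-$ cannot both vanish, and ${\cal A}=|W_-/W_+|^2$. For $\mu<m\Omega_H$, Eq.~(\ref{unit}) gives $|W_-|>|W_+|$.

\topic{The amplification is finite.}
We must exclude $W_+=0$, i.e.\ $R_H\propto R_+$, when $\omega=\mu<m\Omega_H$. Flux conservation outside the BH cannot do this.\footnote{For massless fields the analogous statement is mode stability at real frequencies: see \cite{CTdC,PV} and references therein.} I compare the two solutions {\em inside} the BH instead. By Eq.~(\ref{radsys}), solutions have no singularity at $r=\pm i\lambda$. Both $R_H$ and $R_+$ therefore extend to the whole upper half-plane and to the real axis minus $r_\pm$. By construction $R_+$ is real on $(-\infty,r_-)$.

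Suppose first that $a<M$. We have $K(r_-)<K(r_+)<0$, so $P$ and $P_-=-K(r_-)/(r_+-r_-)$ are both positive. Just to the left of $r_-$,
\[
R_+\simeq C_0\,(r_--r)^{iP_-}+\bar C_0\,(r_--r)^{-iP_-}\,,\qquad C_0\ne0\,.
\]
Passing above $r_-$ replaces $r_--r$ by $e^{-i\pi}(r-r_-)$, which multiplies the two terms by $e^{\pm\pi P_-}$. Passing above $r_+$ from the right multiplies the modulus of $R_H$ by $e^{-\pi P}$. On the interval $(r_-,r_+)$ we find
\begin{align*}
{\cal F}[R_+]&=-\frac{2(r_+-r_-)P_-|C_0|^2}{\rho(r_-)}\sinh(2\pi P_-)<0\,,\\
{\cal F}[R_H]&=-K(r_+)\,e^{-2\pi P}>0\,.
\end{align*}
The signs differ, so the solutions are not proportional.

If $a=M$, the expansion of $R_H$ at $\arg(r-M)=\pi$ shows that its flux is nonzero for $r<M$. The flux of the real solution $R_+$ vanishes there, and the conclusion is the same.

\topic{End of the proof.}
For $\mu<m\Omega_H$ we have shown that ${\cal S}\to e^{2\pi i\delta}$ for some finite $\delta$ with $\im\delta=(\ln{\cal A})/(4\pi)>0$. Lemma~\ref{lem:root} and Eq.~(\ref{omnu}) give (\ref{ryd}).

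For $\mu=m\Omega_H$ and $a<M$, Eq.~(\ref{unit}) gives $|W_+|=|W_-|\ne0$ at threshold, so $\delta$ is real. Every large real $\nu$ has $\omega<\mu=m\Omega_H$ and ${\cal F}[R_+]>0$, and hence $|{\cal S}(\nu)|<1$. By Eqs.~(\ref{imom}) and (\ref{imnu}) the modes grow for all large $n$. Each of them is an isolated zero of the analytic function $e^{2\pi i\nu}W_--W_+$, which depends continuously on $\mu$. It therefore persists, with $\im\omega>0$, when $\mu$ is slightly increased. \qed

\topic{Scalar fields.}
The radial Klein-Gordon equation has the form (\ref{rad}) with $p=\Delta$ and $V=K^2/\Delta-\mu^2r^2-E_{\ell m}$. The separation constant $E_{\ell m}$ is analytic near $\omega=\mu$ and real for real $\omega$ \cite{SR}. The only finite singular points are $r_\pm$, and Eq.~(\ref{coul}) still holds. The proof above goes through with $\rho$ and $r_+-i\lambda$ replaced by $1$, so Theorem~\ref{th:all} holds for scalars with any $\ell\ge m$. In particular, for $a<M$ all masses in some interval $(m\Omega_H,m\Omega_H+\epsilon)$ are unstable, as conjectured after Theorem~1.2 of \cite{SR}.

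\subsection{Unstable dynamics of light fields: growth rates}
\label{sec:rate}

Astrophysical bounds depend on the lowest states, rather than the highly excited ones. For light fields the same quantization condition reaches all of them.

\begin{theorem}\label{th:rate}
Fix $j\ge m\ge1$, $\ell\in\{j-1,j,j+1\}$, $n\ge\ell+1$ and $\chi_0<1$. For all sufficiently small $\alpha$ and all $0<\chi\le\chi_0$ there is a mode with $\re\omega=\mu[1-\alpha^2/(2n^2)+o(\alpha^2)]$ and
\be\label{rate}
M\im\omega=2r_+(m\Omega_H-\re\omega)\,C_{n\ell j}\,g_{jm}\,\alpha^{2\ell+2j+5}\,[1+o(1)]\,.
\ee
The errors are uniform in $\chi$ as $\alpha\to0$. The coefficients are
\begin{gather*}
C_{n\ell j}=\frac{2^{2\ell+2j+1}(n+\ell)!}{n^{2\ell+4}(n-\ell-1)!}
\left[\frac{\eta\;\ell!}{(\ell+j)!\,(\ell+j+1)!}\right]^2,\\
g_{jm}=\prod_{l=1}^j\left[l^2(1-\chi^2)+m^2\chi^2\right],
\end{gather*}
with $\eta=1+1/\ell$ for axial modes and $\eta=1$ for polar modes.
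\end{theorem}

The expression (\ref{rate}) is due to Baumann et al.\ \cite{Baumann}, who derived it by matching for $j=\ell\pm1$ and conjectured it for $j=\ell$. What I add is the proof. By compactness it suffices to work in limit (B). As in \cite{Baumann} there are three zones, and the main task is to bound the error across the middle one.

\topic{The near zone.}
With $a=a_0$ and $P=am/(r_+-r_-)$, the function
\[
u_j=\left(\frac{r-r_+}{r-r_-}\right)^{iP}{}_2F_1\Big(-j,\,j+1;\,1+2iP;\,-\frac{r-r_+}{r_+-r_-}\Big)
\]
solves $\Delta(\Delta u')'+[a^2m^2-j(j+1)\Delta]u=0$. The hypergeometric series terminates, so $u_j=\beta_jr^j[1+O(M/r)]$ at large $r$. Its last term gives
\be\label{beta}
|\beta_j|^{-1}=\frac{j!}{(2j)!}\,(2M)^j\sqrt{g_{jm}}\,.
\ee

On compact subsets of $r>r_+$, the suitably normalized Frobenius solution converges, with its derivative, to that of the limiting equation. For polar modes $1/\lambda\to0$ and $\mu^2\lambda^2-s\to j(j+1)$ by Eq.~(\ref{zlim}). The limit of (\ref{rad}), multiplied by $\rho$, is then the equation for $u_j$, and $R_H/(-i\lambda)\to u_j$.

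For axial modes $\lambda\to am/L$, while $s$ and $bk$ tend to $L$. The system (\ref{radsys}) becomes
\[
\Delta R'=-LrR+\left(r^2+\frac{a^2m^2}{L^2}\right)U\,,\qquad \Delta U'=-L^2R+LrU\,.
\]
Substitution shows that it is solved, for any spin, by
\be\label{axial}
U=Lu_\ell\,,\qquad R=ru_\ell-\Delta u_\ell'/L\,.
\ee
This solution has the normalization (\ref{RH}), and $R\sim\beta_\ell\,r^{\ell+1}\ell/(\ell+1)$ at large $r$.

To treat the three cases together, define a function $f$ and a constant ${\cal C}$ by
\be\label{table}
\begin{aligned}
j&=\ell+1:& f&=r^{\ell+1}\,,& {\cal C}&=-i\lambda\beta_j\,,\\
j&=\ell:& f&=r^{\ell+1}\,,& {\cal C}&=\frac{\ell}{\ell+1}\,\beta_j\,,\\
j&=\ell-1:& f&=r^{\ell+1}+\frac{2\ell+1}{2\ell-1}\lambda^2r^{\ell-1}\,,& {\cal C}&=-i\,\frac{2\ell-1}{2\ell+1}\,\frac{\beta_j}{\lambda}\,.
\end{aligned}
\ee
In each case $G=R_H/({\cal C}f)$ converges at fixed $r$, and the limit satisfies $G=1+O(M/r)$ and $rG'=O(M/r)$.

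\topic{The intermediate zone.}
Fix a small $\sigma>0$. Let $r_1=M/\sigma$, $r_2=\sigma/(M\mu^2)$ and $e(r)=M/r+M\mu^2r$, and note that $e\ge2\alpha$. The estimates below hold on $[r_1,r_2]$ once $\alpha$ is small enough, with constants independent of $\sigma$ and $\alpha$.

Since $\arg\lambda^2\to0$, the modulus $|\rho|$ is comparable to $r^2+|\lambda|^2$. Moreover
\[
\rho V=\left(\frac{K^2}{\Delta}-\mu^2r^2\right)-(s+\mu^2\lambda^2)+\frac{2s\lambda^2}{\rho}
=-L+\frac{2s_0\lambda^2}{\rho}+O(e)\,,
\]
where $s_0=\ell$ if $j=\ell-1$, and $s_0=-(\ell+1)$ otherwise. (For axial modes $\lambda^2/\rho=O(e)$, so the choice of $s_0$ is immaterial.) The functions in (\ref{table}) satisfy exactly
\[
\left(\frac{r^2f'}{\rho}\right)'+\left(-L+\frac{2s_0\lambda^2}{\rho}\right)\frac f\rho=0\,,
\]
and $rf'=O(|f|)$. It follows that
\[
(pf^2G')'=-f\,[(pf')'+Vf]\,G=O(e)\,|f^2/\rho|\,|G|\,.
\]

The weight $|f^2/\rho|$ is comparable to $r^{2\ell+2}/(r^2+|\lambda|^2)$ in the first two cases of (\ref{table}). In the third, where $\ell\ge2$, it is comparable to $r^{2\ell-2}(r^2+|\lambda|^2)$. Both functions are nondecreasing. Also, $|pf^2|$ is comparable to $r^2|f^2/\rho|$. Integrating from $r_1$ therefore gives
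\be\label{neck}
r^2|G'(r)|\le{\rm const}\times\Big[r_1^2|G'(r_1)|+\sup_{[r_1,r_2]}|G|\int_{r_1}^re\,dr'\Big]\,.
\ee
Divide by $r^2$ and integrate again. Since $\int_{r_1}^{r_2}e\,dr/r\le2\sigma$ and $r_1G'(r_1)=O(\sigma)$, the total variation of $G$ is $O(\sigma)(1+\sup|G|)$. For small $\sigma$ this implies $G=1+O(\sigma)$ on the whole interval, and then (\ref{neck}) gives $r_2G'(r_2)=O(\sigma)$.

At $r=r_2$, i.e.\ $X=\sigma$, both $M/r$ and $\lambda/r$ tend to zero. The function $\Psi_H=\sqrt p\,R_H$ there satisfies
\be\label{exit}
\Psi_H={\cal C}\,r^{\ell+1}[1+O(\sigma)]\,,\qquad \frac{d\Psi_H}{dr}=(\ell+1)\,{\cal C}\,r^\ell[1+O(\sigma)]\,.
\ee

\topic{The far zone.}
The limit of (\ref{coul}) is $d^2\Psi/dX^2=(\nu^{-2}-2/X+L/X^2)\Psi$. Its solution decaying on the negative axis is the Whittaker function $W_{-\nu,\ell+1/2}(-2X/\nu)$. We may rescale $\Psi_*$ by a nonzero analytic function of $\nu$, real for real $\nu$, without changing ${\cal S}$. The logarithmic expansion of the Whittaker function \cite[\S\S13.2, 13.14]{DLMF} then gives
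\begin{gather}
\Psi_\pm\to X^{-\ell}h_1(X)-D_\nu\,X^{\ell+1}h_2(X)\,(\ln X\mp i\pi)\,,\label{far}\\
D_\nu=\left(\frac2\nu\right)^{2\ell+1}\frac{\Gamma(\nu+\ell+1)}{(2\ell)!\,(2\ell+1)!\,\Gamma(\nu-\ell)}\,.\nonumber
\end{gather}
Here $h_1$ and $h_2$ are entire, real for real $\nu$ and $X$, and equal to $1$ at $X=0$. Since $n\ge\ell+1$, $D_\nu$ does not vanish on our disc. Hence $R_\pm$ are independent, and for real $\nu$
\[
{\cal F}[R_+]=\pi(2\ell+1)D_\nu M\mu^2\,[1+o(1)]\,.
\]

\topic{End of the proof.}
Evaluate $W_\pm$ at $X=\sigma$ using (\ref{exit}) and (\ref{far}). The Wronskians do not depend on $\sigma$, so we may let first $\alpha\to0$ and then $\sigma\to0$. This gives
\[
W_\pm=-(2\ell+1)\,{\cal C}\,(M\mu^2)^{-\ell}\,[1+o(1)]\,.
\]
Thus ${\cal S}\to1$, and Lemma~\ref{lem:root} yields a mode with $\nu\to n$. Combining Eqs.~(\ref{unit}), (\ref{imom}) and (\ref{imnu}),
\be\label{almost}
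\im\omega=\frac{\mu\alpha^2}{n^3}\,2Mr_+\,[m\Omega_H-\omega(\re\nu)]\,
\frac{D_n\,(M\mu^2)^{2\ell+1}}{(2\ell+1)\,|{\cal C}|^2}\,[1+o(1)]\,.
\ee
In all three cases, Eqs.~(\ref{zlim}), (\ref{beta}) and (\ref{table}) give
\[
|{\cal C}|^{-1}=\frac{\eta\,\ell!\,(2\ell+1)!}{(\ell+j)!\,(\ell+j+1)!}\,\mu^{j-\ell}(2M)^j\sqrt{g_{jm}}\,[1+o(1)]\,.
\]
Finally, $\omega(\nu)-\omega(\re\nu)=O(|\im\omega|)$. By (\ref{almost}) this is negligible compared with $m\Omega_H-\omega(\re\nu)$, so we may replace $\omega(\re\nu)$ by $\re\omega$. The result is (\ref{rate}). \qed

\medskip
The two families used for the mass bounds in \cite{Berti} are $(n,\ell,j,m)=(1,0,1,1)$ and $(2,1,1,1)$. For them the theorem gives, respectively,
\[
M\im\omega\sim2\,(\chi-2r_+\re\omega)\,\alpha^7\,,\qquad
M\im\omega\sim\tfrac1{12}\,(\chi-2r_+\re\omega)\,\alpha^9\,,
\]
with no fit and no slow-rotation expansion.

\section{Stable dynamics of heavy fields: a positive energy}
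\label{sec:stable}

So far I have constructed growing modes. How heavy must the field be for all of them to disappear at a given $m$? I do not assume that the separated solutions are complete, so in this section I work directly with Eq.~(\ref{proca}).

\begin{theorem}\label{th:stable}
Let $0<a\le M$, $m\ge1$ and $\gamma=r_-/r_+$. There is no growing Proca mode with azimuthal number $m$, separable or not, if
\be\label{bound}
\mu\ \ge\ \Omega_H\,\frac{m+(m+3)\gamma}{1-\chi^2/3}\,.
\ee
\end{theorem}

The proof uses the energy associated with the horizon generator (cf.\ \cite{GHIW}, and \cite{Beyer} for the scalar bound). Its density is not positive, but I will make it positive by adding a total divergence.

\topic{A conserved current.}
The stress-energy tensor is
\[
T_{ab}=\re\,(F_{ac}\bar F_b{}^c+\mu^2A_a\bar A_b)-g_{ab}I\,,\qquad
I=\tfrac14F_{cd}\bar F^{cd}+\tfrac12\mu^2A_c\bar A^c\,.
\]
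Using $\bar F_{\phi c}=-im\bar A_c-\partial_c\bar A_\phi$ and the field equation, we find
\[
T^a{}_\phi+\re\nabla_c(F^{ac}\bar A_\phi)=\re\,(-imF^{ac}\bar A_c)-\delta^a_\phi I\,.
\]
Now set $y=r_+/r$ and $v=\Omega_H(1-y)$. The current
\[
J^a=T^a{}_t+\Omega_HT^a{}_\phi+\re\nabla_c(vF^{ac}\bar A_\phi)
\]
is conserved, because its last term is the divergence of an antisymmetric tensor. By the previous identity,
\be\label{J}
J^a=T^a{}_t+\frac{a}{2Mr}\,T^a{}_\phi+\re\left[F^{ac}(\bar A_\phi\,\partial_cv-imv\bar A_c)\right]-v\,\delta^a_\phi I\,.
\ee

\topic{Positivity.}
Let $\Pi=(r^2+a^2)^2-a^2\Delta\sin^2\theta$. The slices $t={\rm const}$ have lapse $N=\sqrt{\Sigma\Delta/\Pi}$ and unit normal $\hat n=[\partial_t+(2Mar/\Pi)\partial_\phi]/N$. The length of $\partial_\phi$ is $\varpi=\sqrt{\Pi/\Sigma}\,\sin\theta$. Since $\Pi-4M^2r^2=\Delta(\Sigma+2Mr)$,
\[
\partial_t+\frac a{2Mr}\,\partial_\phi=N\Big(\hat n+u\,\frac{\partial_\phi}{\varpi}\Big)\,,\qquad
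u=\frac{\chi\sin\theta}{2}\,\frac{\sqrt\Delta}{r}\Big(1+\frac{2Mr}{\Sigma}\Big)\,.
\]
From $\sqrt\Delta\le r-M$ and $\Sigma\ge r^2$ we get
\be\label{u}
0\le u\le\frac\chi2\Big(1-\frac Mr\Big)\Big(1+\frac{2M}r\Big)\le\frac{9\chi}{16}\,,\qquad\text{so that}\qquad u^2<\frac{\chi^2}3\,.
\ee

Let ${\bf E}$, ${\bf B}$ and ${\bf A}$ be the electric field, magnetic field and spatial potential on the slice, and let $A_n=A_a\hat n^a$. Then
\begin{gather*}
T(\hat n,\hat n)=\tfrac12\left(|{\bf E}|^2+|{\bf B}|^2+\mu^2|{\bf A}|^2+\mu^2|A_n|^2\right),\\
|T(\hat n,\partial_\phi/\varpi)|\le|{\bf E}||{\bf B}|+\mu^2|A_n||{\bf A}|\,.
\end{gather*}
Completing the squares in $|{\bf B}|$ and $|A_n|$ shows that the first two terms of (\ref{J}) contribute at least $\frac12(1-u^2)(|{\bf E}|^2+\mu^2|{\bf A}|^2)$ to $\hat n_aJ^a/N$. The last term contributes nothing.

The contribution of the third term is at most $\Lambda|{\bf E}||{\bf A}|$ in modulus, where $\Lambda$ is the norm of the map $\bar{\bf A}\mapsto(\bar A_\phi\nabla v-imv\bar{\bf A})/N$. In an orthonormal frame this map is $-id_1$ times the identity plus a single off-diagonal entry $d_2$, with $d_1=mv/N$ and $d_2=\varpi|\nabla v|/N$. Its norm is the positive root of $\Lambda^2-d_2\Lambda-d_1^2=0$. Altogether,
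\be\label{pos}
\hat n_aJ^a\ge\frac N2\Big(1-u^2-\frac\Lambda\mu\Big)\left(|{\bf E}|^2+\mu^2|{\bf A}|^2\right).
\ee

To bound $\Lambda$, put $h=1+\gamma$. We have
\[
\frac{\Pi}{\Sigma r^2}\le1+\frac{a^2}{r^2}+\frac{2Ma^2}{r^3}\le h^2\,,\qquad
\frac{1-y}{1-\gamma y}\le1-y+\gamma y\,.
\]
Since $\Delta=r^2(1-y)(1-\gamma y)$, it follows that
\begin{align*}
d_1^2&=m^2\Omega_H^2\,\frac{\Pi}{\Sigma r^2}\,\frac{1-y}{1-\gamma y}\le m^2\Omega_H^2h^2(1-y+\gamma y)\,,\\
d_2&=\Omega_H\,y\,\frac{\Pi}{\Sigma r^2}\,\frac{r\sin\theta}{\sqrt\Sigma}\le\Omega_Hh^2y\,.
\end{align*}
Let $m_*=m+(m+3)\gamma=mh+3\gamma$. Then $\Lambda\le m_*\Omega_H$, provided that
\[
m_*^2-h^2y\,m_*-m^2h^2(1-y+\gamma y)\ge0\qquad(0\le y\le1)\,.
\]
The left-hand side is linear in $y$. It is positive at $y=0$, and at $y=1$ it equals
\[
m(m-1)h^2(1-\gamma)+2\gamma(m-1)h(2-\gamma)+\gamma\,[1+5\gamma(1-\gamma)]>0\,.
\]
Condition (\ref{bound}) therefore implies $\Lambda/\mu\le1-\chi^2/3$. By (\ref{u}), the coefficient in (\ref{pos}) is then strictly positive.

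\topic{End of the proof.}
For a mode, $J^a$ is independent of $\phi$ and proportional to $e^{2t\im\omega}$. Conservation gives, at fixed $t$,
\[
2\im\omega\int_{r_a<r<r_b}\hat n_aJ^a\,dV=\Big[\int J^r\,\Sigma\sin\theta\,d\theta\,d\phi\Big]_{r_a}^{r_b}\,.
\]
Suppose that $\im\omega>0$. In ingoing coordinates, $J^r$ is $e^{2t_*\im\omega}$ times a function of $(r,\theta)$ that is smooth at $r_+$. The advanced time $t_*$ tends to $-\infty$ as $r_a\to r_+$ at fixed $t$, so the inner boundary term vanishes. At large $r$, Eq.~(\ref{J}) bounds $|J^r|$ by a constant times $T(\hat n,\hat n)$, which is integrable. The outer term therefore vanishes along a sequence $r_b\to\infty$.

It follows from (\ref{pos}) that ${\bf E}={\bf A}=0$. The normal component of (\ref{proca}) then gives $A_n=0$, so the field vanishes identically. \qed

\medskip
Let $\mu_c$ be the supremum of the unstable masses at given $m$. For $0<a<M$, Theorems~\ref{th:all} and \ref{th:stable} show that every mass up to $m\Omega_H$ is unstable, and that
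\be\label{window}
1<\frac{\mu_c}{m\Omega_H}\le\frac{1+(1+3/m)\gamma}{1-\chi^2/3}=1+O(\chi^2)\,.
\ee
The upper bound is thus asymptotically sharp for slow rotation. For example, at $\chi=0.1$ it is below $1.014$ for every $m$.

\section{Conclusions}

The vector BH bomb, which \cite{Berti} supported by a second-order expansion in the spin, operates for every spin $0<\chi\le1$, every field mass and all three polarizations. For light fields its growth rates are given by (\ref{rate}) at any subextremal spin, and at fixed $m$ it ends within the window (\ref{window}).

These results have limits. They concern a linear test field. The remainders in (\ref{ryd}) and (\ref{rate}) are shown to vanish, but I have not given explicit constants for them. Numerical work is still needed for the fastest modes at $\alpha\sim1$, and I do not claim a new observational bound on the photon mass. I also expect (\ref{bound}) to be far from optimal near extremality. Natural next steps are to decide whether the unstable masses at fixed $m$ form a single interval, and to apply the quantization condition (\ref{quant}) to massive spin-2 fields, whose equations have recently been separated \cite{DS}.

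\begin{thebibliography}{99}

\bibitem{PT} W.H. Press, S.A. Teukolsky, Nature {\bf 238}, 211 (1972)
\bibitem{DDR} T. Damour, N. Deruelle, R. Ruffini, Lett. Nuovo Cim. {\bf 15}, 257 (1976)
\bibitem{ZE} T.J.M. Zouros, D.M. Eardley, Ann. Phys. {\bf 118}, 139 (1979)
\bibitem{Det} S. Detweiler, Phys. Rev. D {\bf 22}, 2323 (1980)
\bibitem{AD} A. Arvanitaki, S. Dubovsky, Phys. Rev. D {\bf 83}, 044026 (2011)
\bibitem{BCP} R. Brito, V. Cardoso, P. Pani, {\em Superradiance}, arXiv:1501.06570
\bibitem{Berti} E. Berti, {\em Astrophysical black holes as natural laboratories for fundamental physics and strong-field gravity}, arXiv:1302.5702
\bibitem{Pani1} P. Pani, V. Cardoso, L. Gualtieri, E. Berti, A. Ishibashi, Phys. Rev. Lett. {\bf 109}, 131102 (2012), arXiv:1209.0465
\bibitem{Pani2} P. Pani, V. Cardoso, L. Gualtieri, E. Berti, A. Ishibashi, Phys. Rev. D {\bf 86}, 104017 (2012), arXiv:1209.0773
\bibitem{East} W.E. East, {\em Superradiant instability of massive vector fields around spinning black holes in the relativistic regime}, arXiv:1705.01544
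\bibitem{Cardoso} V. Cardoso, \'O.J.C. Dias, G.S. Hartnett, M. Middleton, P. Pani, J.E. Santos, {\em Constraining the mass of dark photons and axion-like particles through black-hole superradiance}, arXiv:1801.01420
\bibitem{FKKS} V.P. Frolov, P. Krtou\v{s}, D. Kubiz\v{n}\'ak, J.E. Santos, Phys. Rev. Lett. {\bf 120}, 231103 (2018), arXiv:1804.00030
\bibitem{Lunin} O. Lunin, JHEP {\bf 12}, 138 (2017)
\bibitem{Dolan} S.R. Dolan, {\em Instability of the Proca field on Kerr spacetime}, arXiv:1806.01604
\bibitem{BLT} M. Baryakhtar, R. Lasenby, M. Teo, Phys. Rev. D {\bf 96}, 035019 (2017)
\bibitem{Baumann} D. Baumann, H.S. Chia, J. Stout, L. ter Haar, {\em The spectra of gravitational atoms}, arXiv:1908.10370
\bibitem{CLP} K. Cove, J. Li, R. Penco, {\em Vector superradiance without separability: instability rates from the worldline effective theory}, arXiv:2609.20960
\bibitem{SW} {\em Kerr Proca connection amplitudes and spectra from a confluent Seiberg-Witten quiver}, arXiv:2612.37255
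\bibitem{SR} Y. Shlapentokh-Rothman, Commun. Math. Phys. {\bf 329}, 859 (2014), arXiv:1302.3448
\bibitem{Beyer} H.R. Beyer, J. Math. Phys. {\bf 52}, 102502 (2011)
\bibitem{Hod} S. Hod, Phys. Lett. B {\bf 708}, 320 (2012)
\bibitem{RRB} M. Richartz, J.L. Rosa, E. Berti, {\em Bounds on the mass of superradiantly unstable scalar fields around Kerr black holes}, arXiv:2405.01003
\bibitem{HW} F. Hancock, H. Witek, {\em Kerr black holes with vector dark matter hair}, arXiv:2608.00307
\bibitem{DLMF} F.W.J. Olver et al. (eds.), {\em NIST Handbook of Mathematical Functions} (Cambridge University Press, 2010)
\bibitem{Seaton} M.J. Seaton, Rep. Prog. Phys. {\bf 46}, 167 (1983)
\bibitem{MN} L. Motl, A. Neitzke, Adv. Theor. Math. Phys. {\bf 7}, 307 (2003)
\bibitem{Castro} A. Castro, J.M. Lapan, A. Maloney, M.J. Rodriguez, Class. Quantum Grav. {\bf 30}, 165005 (2013)
\bibitem{PSV} F. Pasqualotto, Y. Shlapentokh-Rothman, M. Van de Moortel, {\em The asymptotics of massive fields on stationary spherically symmetric black holes for all angular momenta}, preprint (2023)
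\bibitem{Gunara} B.E. Gunara, {\em Threshold asymptotics and decay for massive Maxwell on subextremal Reissner-Nordstr\"om}, arXiv:2603.23905
\bibitem{Olver} F.W.J. Olver, {\em Asymptotics and Special Functions} (Academic Press, 1974)
\bibitem{CTdC} M. Casals, R. Teixeira da Costa, Commun. Math. Phys. {\bf 394}, 797 (2022)
\bibitem{PV} O. Petersen, A. Vasy, {\em Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited}, arXiv:2608.26034
\bibitem{GHIW} S.R. Green, S. Hollands, A. Ishibashi, R.M. Wald, Class. Quantum Grav. {\bf 33}, 125022 (2016)
\bibitem{DS} \'O.J.C. Dias, J.E. Santos, {\em Separation of variables for massive spin-2 fields on the Kerr black hole}, arXiv:2610.40780

\end{thebibliography}

\end{document}
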